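\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\A}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\un}{\mathbf 1}
\newcommand{\cA}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\Be}{\mathscr B^{\mathrm{eff}}}
\newcommand{\D}{\mathscr D}
\newcommand{\K}{\mathscr K}
\newcommand{\T}{\mathscr T}
\newcommand{\V}{\mathscr V}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\colim}{colim}

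\begin{document}

\title{Niveau filtration and the axioms of motivic realizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homology theories of algebraic varieties which have localization
sequences and a suspension isomorphism for the affine line, the cyclic
permutation of three coordinates acting trivially. We assume no transfers, no
proper direct images, no \'etale inverse images and no lift to complexes or
spectra. The main result is that, over any noetherian base of finite dimension,
these theories are exactly the cohomological functors on compact motivic
spectra. We then extend to all of them D\'eglise's formula for the differentials
of the coniveau spectral sequence and the theorem of Bloch and Ogus, and we
determine which complexes occur on the first page.
\end{abstract}

\maketitle

\section*{Introduction}

Very little is needed to construct the niveau spectral sequence of a homology
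theory: a long exact sequence for each closed subvariety is enough. Much more is
usually required in order to compute it. Bloch and Ogus \cite{BO} identified its
second page using proper direct images, \'etale inverse images, fundamental
classes and Poincar\'e duality. Rost \cite{Ros} described complexes of the kind
found on the first page by means of cycle modules, which carry four operations
subject to a long list of relations.

D\'eglise \cite{Deg} showed that this structure is present as soon as the theory
comes from mixed motives. Let $k$ be a perfect field, $\cA$ a Grothendieck
abelian category and $H:DM_{gm}(k)^{op}\to\cA$ a cohomological functor. His main
result is that, on a smooth $k$-scheme, the component of the first differential
from a point $x$ to an immediate specialization $y$ is
\begin{equation}\tag{$*$}\label{eq:weil}
d^x_y=\sum_{z\mapsto y}\Tr_{\kappa(z)/\kappa(y)}\circ\,\partial_{v_z}.
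\end{equation}
Here $z$ runs over the points above $y$ in the normalization of
$\overline{\{x\}}$, and $\partial_{v_z}$ is the residue for the corresponding
valuation. He deduces the theorem of Bloch and Ogus for $H$. After the work of
Morel \cite{Mor} and Feld \cite{Fel} over a perfect field, the computation was
extended to motivic spectra over a base by D\'eglise, Feld and Jin \cite{DFJ}.

The purpose of this paper is to remove the hypothesis that the theory is of
motivic origin. Fix a noetherian scheme $S$ of finite dimension, and call
\emph{variety} a separated $S$-scheme of finite type. A \emph{stable homology
theory} (Definition \ref{df:theory}) consists of objects $H_i(X,n)$ of $\cA$,
covariant for closed immersions and contravariant for open immersions, with
long exact sequences
$$
\cdots\to H_i(Z,n)\to H_i(X,n)\to H_i(X-Z,n)\to H_{i-1}(Z,n)\to\cdots
$$
and isomorphisms $H_i(X,n)\simeq H_i(X\times\A^1,n+1)$, such that the cyclic
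permutation of the coordinates acts trivially on $H_i(X\times\A^3,n)$. No
functoriality is given for morphisms other than immersions. Write $\SH(S)^c$ for
the category of compact motivic spectra, and put $M(X)=f_!\un$ for a variety
$f:X\to S$.

\begin{thm*}[Th. \ref{thm:main}]
The formula $H_i(X,n)=\Phi\big(M(X)(n)[2n+i]\big)$ defines an equivalence
between the category of cohomological functors $\Phi:(\SH(S)^c)^{op}\to\cA$ and
the category of stable homology theories with values in $\cA$.
\end{thm*}

The transfers in \eqref{eq:weil} thus become part of the conclusion.

\begin{thm*}[Th. \ref{thm:diff} and \ref{thm:BO}]
Let $H$ be a stable homology theory.
\begin{enumerate}
\item Assume that $S$ is excellent and has a dimension function. Then there is a
unique family of transfers, indexed by finite field extensions, for which
\eqref{eq:weil} gives the first differential of the niveau spectral sequence of
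every variety.
\item Assume that $S$ is the spectrum of an arbitrary field. Then on a smooth
variety the lines of the first page are the sections of flasque resolutions of
the Zariski sheaves associated with $H$. The second page is the cohomology of
these sheaves.
\end{enumerate}
\end{thm*}

Both theorems fail without the axiom on the cyclic permutation (Remark
\ref{rem:sharp}). The situation of \cite{Deg} is the case where $\Phi$ factors
through $DM_{gm}(k)$.

Our last result describes the possible lines of the first page. A \emph{stable
residue system} (Definition \ref{df:res}) retains from the data of a cycle
module only the differentials and the maps attached to the extensions $K(t)/K$.

\begin{thm*}[Th. \ref{thm:heart}]
Assume that $S$ is excellent with a dimension function $\delta$. Then the
$\delta$-homotopy t-structure on $\SH(S)$ is detected on fields, and its heart
is equivalent to the category of stable residue systems.
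\end{thm*}

No prime is inverted here. Detection on fields was proved by Bondarko and
D\'eglise \cite{BD} under hypotheses of resolution of singularities. The
description of the heart in \cite{DFJ}, by Milnor--Witt cycle modules, is made
rationally, or in equal characteristic after inverting the exponential
characteristic.

In concrete terms, every stable homology theory has proper direct images and
smooth inverse images. A natural transformation which respects the localization
sequences and the suspension isomorphisms commutes with them, and with every
other operation coming from $\SH(S)^c$.

\subsubsection*{Organization of the paper}
Section 1 shows that $\SH(S)$ is obtained from the category of varieties and
partially defined closed immersions by imposing localization sequences and
inverting the affine line. This settles the case of theories with values in
spectra. Section 2 treats theories with values in an abelian category, by
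realizing the homotopy colimit of any diagram of varieties, up to suspension, as
an ind-variety. Section 3 deals with the spectral sequence.

\subsubsection*{Foreword}
Other axioms for the theorem of Bloch and Ogus are given in \cite{CTHK}. They
concern cohomology with supports and include \'etale excision. Our homology
theories are those of Jannsen and Saito \cite{JS}, with proper morphisms
replaced by closed immersions. Related categories of varieties appear in
\cite{Cam} and \cite{Kui}.

Several ideas are borrowed. The condition on the cyclic permutation goes back to
Voevodsky (see \cite{Rob}). The commutator in Lemma \ref{lm:null} is inspired by
the proof of $\mathbb P^1$-homotopy invariance in \cite{AHI}. The class of Lemma
\ref{lm:class} is a variant of the specialization maps of \cite{Ros,DJK}.
Deducing duality from a class of the diagonal is the method of Zavyalov and
Scholze \cite{Zav,Sch}. Section 2 uses the arrangement of coordinate subspaces
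attached to a simplicial complex, and Segal's unravelling of a nerve \cite{Seg}.
The proof of Theorem \ref{thm:BO} is Gabber's, and the truncations in Theorem
\ref{thm:heart} are a form of Deligne's d\'ecalage.

\section*{Notations and conventions}

Schemes are of finite type over $S$. An \emph{$X$-variety} is a separated
$X$-scheme. We write $p:\A^1_X\to X$ for the projection and $s$ for its zero
section. A superscript $c$ denotes compact objects.

A \emph{system} is a contravariant functor from schemes to symmetric monoidal
$\infty$-categories. It is \emph{motivic} if its values are stable and
presentable, the tensor products and the functors $f^*$ preserve colimits, and:
\begin{itemize}
\item for $f$ smooth, $f^*$ has a left adjoint $f_\sharp$ satisfying base change
and the projection formula;
\item the value on $\emptyset$ is zero and, for a closed immersion $i$ with
complement $j$, the functor $i_*$ is fully faithful and
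$j_\sharp j^*\to\id\to i_*i^*$ is a cofibre sequence;
\item $p^*$ is fully faithful and $p_\sharp s_*\un$ is invertible.
\end{itemize}
A morphism between such systems is \emph{motivic} if it preserves colimits and
commutes with the functors $f_\sharp$. We will use the following results.
\begin{itemize}
\item[(A)] (\cite{Ayo}, \cite[2.4.50, 2.4.53]{CD}.) A motivic system has the six
operations. In particular, for $h$ proper, $h_*$ satisfies base change and the
projection formula, and commutes with the functors $f_\sharp$ in cartesian
squares and with motivic morphisms. In $\SH$ the objects $f_!\un$ are compact
\cite[\S4.2]{CD}.
\item[(B)] (\cite[Th. 7.14]{DG}.) The system $\SH$ is initial among motivic
systems and motivic morphisms.
\end{itemize}

\tableofcontents

\section{Motivic spectra and localization sequences}

\subsection{Definition}

\subsubsection{Homology theories}

\begin{num}
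Let $\V_X$ be the category whose objects are the $X$-varieties, a morphism
$Y\to Y'$ being an open subscheme $U\subset Y$, its \emph{domain}, together with
a closed $X$-immersion $U\to Y'$. Morphisms compose as partially defined maps.
The empty scheme is a zero object and $\times_X$ is a symmetric monoidal
structure. We write $\V$ for $\V_S$, or for the system $X\mapsto\V_X$.

A \emph{closed pair} $(Y,Z)$, with $Z$ a closed subscheme of $Y$, gives a square
\begin{equation}\label{eq:square}
\begin{split}
\xymatrix@=14pt{Z\ar[r]\ar[d]&Y\ar[d]\\ \emptyset\ar[r]&Y-Z.}
\end{split}
\end{equation}
A morphism $(Y,Z)\to(Y',Z')$ is a morphism $Y\to Y'$ whose restriction to $Z$
factors through $Z'$. It induces a morphism $Y-Z\to Y'-Z'$.
\end{num}

\begin{df}\label{df:theory}
A \emph{homology theory} is a family of functors $H_i:\V\to\cA$, $i\in\ZZ$, with
maps $\partial:H_i(Y-Z)\to H_{i-1}(Z)$, natural in closed pairs, such that the
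sequences
$\cdots\to H_i(Z)\to H_i(Y)\to H_i(Y-Z)\to H_{i-1}(Z)\to\cdots$ are exact.

A \emph{stable homology theory} is a family of homology theories $H(-,n)$,
$n\in\ZZ$, with isomorphisms of homology theories
$H(-,n)\simeq H(-\times\A^1,n+1)$, such that the cyclic permutation $\sigma$ of
the coordinates acts trivially on every $H_i(Y\times\A^3,n)$. Morphisms are the
natural transformations compatible with $\partial$ and with these isomorphisms.
\end{df}

A homology theory vanishes on $\emptyset$, inverts $Y_{red}\to Y$ and sends
finite disjoint unions to direct sums. We put $C=\A^1-\{1\}$.

\begin{lm}\label{lm:null}
In a stable homology theory, the zero sections $Y\to Y\times C$ and
$Y\to Y\times\A^2$ induce the zero map.
\end{lm}
\begin{proof}
Even permutations act trivially on $H(Y\times\A^m)$, since they are products of
$3$-cycles. Let $g,g'$ be automorphisms of $\A^2$. On $\A^4$, the automorphism
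$g\times1$ is conjugate by an even permutation to $1\times g$, which commutes
with $g'\times1$. By stability, the actions of $g$ and $g'$ on $H(Y\times\A^2)$
commute. Now $(x,y)\mapsto(x+1,y)$ is the commutator of $(x,y)\mapsto(x+y,y)$
and $(x,y)\mapsto(x,y+1)$. Hence translation by $1$ acts trivially on
$H(Y\times\A^1)$, and the sections $0$ and $1$ induce the same map. The
composite of the section $1$ with $Y\times\A^1\to Y\times C$ is zero in $\V$.
This proves the first assertion. The second follows by composing with the closed
immersion $C\to\A^2$, $t\mapsto(t,t/(1-t))$.
\end{proof}

\subsubsection{The universal theory}

\begin{num}
Let $\Be(X)$ be the $\infty$-category of functors from $\V_X$ to spectra which
vanish on $\emptyset$ and make the squares \eqref{eq:square} cartesian. These
squares are stable under products, so $\Be(X)$ is a monoidal localization of the
category of all functors, with Day convolution. The Yoneda embedding gives a
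monoidal functor $M_X:\V_X^{op}\to\Be(X)$, whose values are compact generators.
It is universal among the monoidal functors to stable presentably symmetric
monoidal $\infty$-categories which satisfy the same two conditions.

We put $L=M_X(\A^1_X)$ and $\B(X)=\Be(X)[L^{-1}]$, the formal inversion of
\cite[\S2.1]{Rob}. The automorphism group of an invertible object is
commutative, so $\sigma$ acts trivially on $L^3$ in the homotopy category of
$\B(X)$. Thus a cohomological functor $\Phi$ on $\B(S)$ gives a stable homology
theory $\Phi(M_S(Y)\otimes L^{-n}[i])$.

The right adjoint of $-\otimes L$ on $\Be(X)$ is $\Omega F=F(-\times\A^1)$. Let
$\T(X)$ be the category of sequences $(F_n)_{n\in\ZZ}$ in $\Be(X)$ with
equivalences $F_n\simeq\Omega F_{n+1}$. It is the colimit of $\Be(X)$ along
$-\otimes L$ among presentable $\infty$-categories. So there is a canonical
functor $\pi:\T(X)\to\B(X)$.
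\end{num}

\begin{lm}\label{lm:tel}
The right adjoint of $\pi$ is fully faithful. Its image consists of the
sequences such that $\sigma$ is homotopic to the identity on each $\Omega^3F_n$.
\end{lm}
\begin{proof}
Let $\FF=\coprod_mB\Sigma_m$ be the free $E_\infty$-monoid on one generator. It
acts on $\Be(X)$ through $L$. For a space $A$ with an action of $\FF$, put
$\B_A=\Be(X)\otimes_{\mathcal P(\FF)}\mathcal P(A)$, where $\mathcal P$ denotes
presheaves of spaces. For the group completion $\FF^{gp}$ this is $\B(X)$, by
the universal property. For the telescope
$\FF_\infty=\colim(\FF\xrightarrow{+1}\FF\to\cdots)$ it is $\T(X)$. Passing to
right adjoints in the bar construction, we get
$$\B_A=\lim_{[k]\in\Delta}\Fun(\FF^k\times A,\Be(X)),$$
and the right adjoint of $\pi$ is restriction along $\FF_\infty\to\FF^{gp}$.

By the theorem of Barratt--Priddy--Quillen, this map is the plus construction of
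$\ZZ\times B\Sigma_\infty$. Its fibres are acyclic. So in each cosimplicial
degree restriction is fully faithful, and its image consists of the functors
which kill the infinite alternating group in the homotopy category. It follows
that the limit functor is fully faithful, and that its image is determined by
this condition in degree $0$. The degree $0$ component of $(F_n)$ is given on
the $n$-th copy of $\FF$ by the objects $\Omega^mF_n$ with their
$\Sigma_m$-actions. As $3$-cycles generate the alternating groups, the lemma
follows.
\end{proof}

\begin{num}\label{num:funct}
In particular the objects $M_X(Y)\otimes L^n$ generate $\B(X)$. Base change of
varieties makes $\B$ a system. For $f:Y\to X$ separated, the forgetful functor
$\V_Y\to\V_X$ is $\V_X$-linear and preserves the squares \eqref{eq:square}. It
therefore extends to a $\B(X)$-linear functor $f_!:\B(Y)\to\B(X)$ preserving
colimits. Linear natural transformations extend in the same way. So the functors
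$f_!$ are compatible with composition and base change, and satisfy the
projection formula.

Let $i:Z\to X$ be a closed immersion with complement $j:U\to X$. We have
$\Hom_{\V_X}(W,Y)=\Hom_{\V_Z}(W,Y_Z)$ for $W$ over $Z$, and
$\Hom_{\V_X}(Y,W)=\Hom_{\V_U}(Y_U,W)$ for $W$ over $U$. Hence $i_!=i_*$ and
$j_!=j_\sharp$, and both are fully faithful. The sequence
$j_\sharp j^*\to\id\to i_*i^*$ is a cofibre sequence on generators by
definition, hence on all objects.
\end{num}

\subsection{Computations}

\subsubsection{The class of a principal divisor}

\begin{lm}\label{lm:class}
For each function $a$ on a scheme $X$, with zero scheme $V(a)$, there is a map
$c(a):M_X(V(a))\otimes L\to\un$ in $\B(X)$, with the following properties.
\begin{enumerate}
\item It is compatible with base change.
\item If $u$ is a unit, $c(ua)$ and $c(a)$ differ by an automorphism of their
source.
\item If $a=\pm x+b$ on $\A^1_X$, with $b\in\mathcal O(X)$, then $p_!c(a)$ is
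invertible.
\end{enumerate}
\end{lm}
\begin{proof}
Put $G=C-\{0\}$. By Lemma \ref{lm:null} and the Yoneda lemma, the map
$M_S(C)\to\un$ given by the zero section vanishes in $\B(S)$. So the boundary
$\partial:\un\to M_S(G)[1]$ is a split monomorphism.

Let $D_a\subset X\times C\times\A^1$ be defined by $ty=a$. Its fibre over $t=0$
is $V(a)\times\A^1$, and the complement projects isomorphically onto
$X\times G$. We get a boundary map
$$\partial_a:M_X(V(a))\otimes L\to M_X(X\times G)[1].$$
For $X=\A^1_S$ and $a=x$, the scheme $D_x$ is $C\times\A^1$ with coordinates
$(t,y)$. Thus $p_!\partial_x:L\to L\otimes M_S(G)[1]$ is isomorphic, as an
arrow, to $L\otimes\partial$. Choose a retraction of $p_!\partial_x$. Since $L$
is invertible, it has the form $L\otimes\gamma$ with $\gamma:M_S(G)[1]\to\un$.

We put $c(a)=\gamma_X\circ\partial_a$, where $\gamma_X$ is the inverse image of
$\gamma$. Point (1) is clear. The isomorphism $D_a\to D_{ua}$, $y\mapsto uy$, is
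the identity on $X\times G$, which gives (2). Point (3) holds for $a=x$ by the
choice of $\gamma$, and the general case follows by an automorphism of $\A^1_X$.
\end{proof}

\subsubsection{Smooth and proper morphisms}

We call \emph{basic} an \'etale morphism $Y\to X$ where $Y$ is an open subscheme
of $V(P)\subset\A^1_X$ on which $P'$ is invertible, for some
$P\in\mathcal O(X)[x]$.

\begin{prop}\label{prop:motivic}
The system $\B$ is motivic. Moreover $p_\sharp\simeq L^{-1}\otimes p_!$, and
$f_\sharp\simeq f_!$ when $f$ is basic \'etale.
\end{prop}
\begin{proof}
Recall that if $\eta:\id\to GF$ and $\epsilon:FG\to\id$ have both triangular
composites invertible, then $\eta$ is the unit of an adjunction and $\epsilon$
is the counit of one.

\emph{The affine line.} Let $p_1,p_2:\A^2_X\to\A^1_X$ be the projections and put
$c=c(x_1-x_2)$. For $A$ in $\B(\A^1_X)$, the map $p_{1!}(c\otimes p_2^*A)$ has
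source $A\otimes L$ and target $p^*p_!A$. It defines
$\eta:\id\to p^*(L^{-1}\otimes p_!)$. Let $\epsilon$ be the equivalence
$L^{-1}\otimes p_!p^*\simeq\id$. By the projection formula,
$$
p_{1!}(c\otimes p_2^*p^*B)\simeq p_{1!}(c)\otimes p^*B,\qquad
p_!p_{1!}(c\otimes p_2^*A)\simeq p_!(p_{2!}(c)\otimes A).
$$
Both maps are invertible by Lemma \ref{lm:class}(3). So $p^*$ is fully faithful
with left adjoint $L^{-1}\otimes p_!$, and $p_\sharp s_*\un=L^{-1}$. Base change
and the projection formula hold for $p_\sharp$, because the image of $p^*$ and
the kernel of $p_!$ are preserved by base change and by $-\otimes p^*B$.

\emph{Basic \'etale morphisms.} Let $f:Y\to X$ be basic. For a $Y$-variety $W$,
the graph of $W\to Y$ is open in $W\times_XY$. This defines a linear
transformation $\eta:\id\to f^*f_!$, compatible with base change. Define
$\tau:M_X(Y)\to\un$ so that $\tau\otimes L$ is the composite
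$$M_X(Y)\otimes L\to M_X(V(P))\otimes L\xrightarrow{p_!c(P)}L,$$
and put $\epsilon=\tau\otimes-:f_!f^*\to\id$.

We claim that the endomorphism $d=f^*\tau\circ\eta_\un$ of $\un_Y$ is
invertible. Over $Y$ we have $P=(x-y)Q$, where $y$ is the tautological root and
$Q(y)=P'(y)$ is a unit. Put $\Delta=V(x-y)$. Then $d\otimes L$ is the image
under $p_!$ of the restriction $\chi$ of $c(P)$ to the direct summand
$M_{\A^1_Y}(\Delta)\otimes L$. This summand is in the image of $j_\sharp$, for
$j$ the inclusion of $\{Q\neq0\}$. So $\chi$ is determined by $j^*\chi$. By
points (1) and (2) of Lemma \ref{lm:class}, $\chi$ is $c(x-y)$ up to an
automorphism of the source. Point (3) proves the claim.

The first triangular composite is $d\otimes f^*B$. On the generator $M_Y(W)$,
with $g:W\to Y$, the second one is $(fg)_!(g^*d)$, because
$-\otimes M_X(W)=(fg)_!(fg)^*$. So $\eta$ is the unit of an adjunction between
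$f_!$ and $f^*$. As $\eta$ is linear and compatible with base change, the two
required formulas hold.

\emph{General case.} The source of a smooth morphism $f$ is covered by open
immersions $j$ such that $fj$ is a composite of open immersions, basic \'etale
morphisms and projections $p$. The objects $j_\sharp A$ generate under colimits,
and the left adjoint of $f^*$ is defined on them by $(fj)_\sharp A$. So
$f_\sharp$ exists. The two formulas hold on these generators, hence always.
\end{proof}

For $g:P\to X$ separated, the closed immersions $W\to W\times_XP$ given by the
graphs define a transformation $g^*g_!\to\id$.

\begin{lm}\label{lm:proper}
If $g$ is proper, the adjoint transformation $g_!\to g_*$ is invertible.
\end{lm}
\begin{proof}
Let $f:Y\to X$ be separated, and let $f'$, $g'$ be the base changes of $f$, $g$
to $Y\times_XP$. The equivalence $g^*f_!\simeq f'_!g'^*$ has a mate
$e_f:f_!g'_*\to g_*f'_!$, compatible with composition in $f$. The map of the
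lemma on $A$ is $e_g$ evaluated on $\Delta_*A$, where $\Delta$ is the diagonal
of $g$. We show that $e_f$ is always invertible. By Proposition
\ref{prop:motivic} we may use (A).

If $f$ is an immersion, proper base change shows that both sides vanish on every
subscheme disjoint from $Y$, and that $f^*e_f$ is the identity. So $e_f$ is
invertible.

Let $f=p$. Every object is an extension of an object $p'^*B$ by an object $A$
with $p'_\sharp A=0$. On $A$ both sides vanish, since
$p_\sharp g'_*\simeq g_*p'_\sharp$. On $p'^*B$, the map $e_p$ is the equivalence
$L\otimes g_*B\to g_*(L\otimes B)$.

In general, $Y$ has a finite stratification by immersions $k:Y_0\to Y$ such that
$fk$ factors through an immersion into some $\A^n_X$. Then $e_k$ and $e_{fk}$
are invertible, so $e_f$ is invertible on the image of $k'_!$. These images
generate under extensions.
\end{proof}

\subsection{Comparison with motivic spectra}

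\begin{num}
Let $\K_X$ be the category of pairs $(P,Y)$, with $P$ proper over $X$ and $Y$
open in $P$. A morphism $(P,Y)\to(P',Y')$ is an $X$-morphism $\phi:P\to P'$ such
that $\phi^{-1}Y'\subset Y$ and $\phi^{-1}Y'\to Y'$ is a closed immersion.
Forgetting $P$ defines a morphism of systems $\lambda:\K\to\V$.
\end{num}

\begin{lm}\label{lm:loc}
The functor $\lambda:\K_X\to\V_X$ is the $\infty$-categorical localization at
the class $\mathcal W$ of morphisms which it inverts.
\end{lm}
\begin{proof}
It is essentially surjective by Nagata's theorem. So it suffices to show that,
for each functor $F$ from $\K_X$ to spaces which inverts $\mathcal W$, the left
(or the right) Kan extension of $F$ along $\lambda$ restricts to $F$.

Consider first the restriction $\lambda_0$ of $\lambda$ to the subcategories of
everywhere defined morphisms. Let $\mathcal C(Y)$ be the cofiltered ordered set
of compactifications in which $Y$ is schematically dense. Given $(P',Y')$ and a
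closed immersion $Y\to Y'$, there is at most one extension $\phi:P\to P'$ for
each $P\in\mathcal C(Y)$. It satisfies $\phi^{-1}Y'=Y$, since $Y\to\phi^{-1}Y'$
is proper and dense. Taking the closure of the graph shows that $\phi$ exists
for all sufficiently fine $P$. Thus $\mathcal C(Y)$ is coinitial in
$Y/\lambda_0$, and the right Kan extension along $\lambda_0$ at $Y$ is
$\lim_{\mathcal C(Y)}F\simeq F(P,Y)$. Hence $\lambda_0$ is a localization.

Now $\lambda_0/Y$ is a full subcategory of $\lambda/Y$. The inclusion has a left
adjoint, which replaces $(P',Y')$ by $(P',U)$, where $U$ is the domain of
$Y'\to Y$. So the inclusion is cofinal, and the left Kan extensions of $F$ along
$\lambda$ and $\lambda_0$ have the same values. The second one restricts to $F$,
because $\lambda_0$ is a localization.
\end{proof}

\begin{thm}\label{thm:SH}
The motivic morphism $\alpha:\SH\to\B$ given by {\rm(B)} is an equivalence. Its
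inverse sends $M_X(Y)$ to $f_!\un$, for $f:Y\to X$.
\end{thm}
\begin{proof}
\emph{Construction of the inverse.} For a system $\D$, let $\D^\flat(X)$ be the
Grothendieck construction of $\D$ over proper $X$-schemes. Its objects are pairs
$(P,A)$ with $A\in\D(P)$. A morphism $(P',A')\to(P,A)$ is a map $\phi:P\to P'$
with a map $\phi^*A'\to A$. With the external tensor product, $\D^\flat$ is a
system, functorial in $\D$ (see \cite[App. A]{DG}). If $\D$ is motivic, the
morphism $A\mapsto(X,A)$ has the right adjoint $\Gamma(P,A)=g_*A$, where
$g:P\to X$. By (A), $\Gamma$ is a morphism of systems and
$\alpha\Gamma\simeq\Gamma\alpha^\flat$.

Let $\Op(X)$ be the ordered set of open subsets of $X$, with intersection as
tensor product. If $\D$ is motivic, the objects $j_\sharp\un\to\un$ span a
subcategory of $\D(X)_{/\un}$ whose mapping spaces are empty or contractible. So
there is an essentially unique morphism of systems $u:\Op\to\D$ sending each
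open immersion $j:U\to X$ to the counit $j_\sharp\un\to\un$. Since $\K^{op}$ is
a subsystem of $\Op^\flat$, we obtain
$$m_\D=\Gamma u^\flat:\K^{op}\to\D,\qquad(P,Y)\mapsto g_*j_\sharp\un,$$
and $\alpha m_\SH\simeq m_\B$.

In $\SH$ we have $g_*j_\sharp\un=f_!\un$. So $m_\SH$ inverts $\mathcal W$, and
by Lemma \ref{lm:loc} it factors uniquely through a morphism of systems
$\V^{op}\to\SH$. This morphism kills $\emptyset$, makes the squares
\eqref{eq:square} cartesian and sends $\A^1$ to $\un(-1)[-2]$. It therefore
extends to $\beta:\B\to\SH$, with $\beta M\lambda\simeq m_\SH$.

\emph{The composite $\alpha\beta$.} For $\D=\B$, the morphism $u$ is the
composite of $\Op\to\V^{op}$ with $M$. For $(P,Y)$ in $\K_X$, the graph
$Y\to Y\times_XP$ defines a morphism $(X,Y)\to(P,Y)$ in the ordinary category
$(\V^{op})^\flat(X)$. It is natural in $(P,Y)$, monoidal and compatible with
base change. Applying $\Gamma M^\flat$, we get a transformation
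$M\lambda\to m_\B$ of morphisms of systems. Its components are the maps
$g_!j_!\un\to g_*j_!\un$, which are invertible by Lemma \ref{lm:proper}. Hence
$\alpha\beta M\lambda\simeq m_\B\simeq M\lambda$. Lemma \ref{lm:loc} and the
universal property of $\B$ give $\alpha\beta\simeq\id$.

\emph{The composite $\beta\alpha$.} By (B), it remains to show that $\beta$ is
motivic. It commutes with $j_\sharp$ for $j$ an open immersion, by the
localization sequence.

Let $h:X'\to X$ be proper, and let $(P,Y)$ be in $\K_{X'}$, with $g:P\to X'$. By
Lemma \ref{lm:proper}, $h_*M_{X'}(Y)=M_X(Y)$, and the counit is induced by the
graph $Y\to Y\times_XX'$. This graph lifts to the morphism
$(P,Y)\to(P\times_XX',Y\times_XX')$ of $\K_{X'}$. So on $M_{X'}(Y)$ the exchange
map $\beta h_*\to h_*\beta$ is the canonical equivalence
$(hg)_*j_\sharp\un\simeq h_*g_*j_\sharp\un$. Thus $\beta$ commutes with $h_*$,
and $\beta f_!\simeq f_!\beta$ for all separated $f$.

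In both systems, $p^*$ is fully faithful and $p_\sharp$ has the same kernel as
$p_!$. As $\beta$ preserves this kernel and the image of $p^*$, it commutes with
$p_\sharp$.

Let $f:Y\to X$ be basic \'etale, and let $Q$ be the cofibre of
$f_\sharp\beta A\to\beta f_\sharp A$. We prove $Q=0$ by induction on the maximal
cardinality of the geometric fibres of $f$. The base change of $f$ along itself
is the disjoint sum of the identity and of a basic \'etale morphism with smaller
fibres. So $f^*Q=0$, and there are no nonzero maps from objects $f_\sharp B$ to
shifts of $Q$. But $Q$ is the cofibre of a map between two such objects, since
$\beta f_\sharp A\simeq f_!\beta A\simeq f_\sharp\beta A$. Hence $Q=0$. The case
of any smooth morphism follows on generators, as in Proposition
\ref{prop:motivic}.
\end{proof}

From now on we identify $\B(S)$ with $\SH(S)$, and write $M$, $\Be$, $\T$ for
$M_S$, $\Be(S)$, $\T(S)$.

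\section{Homological realization}

\subsection{Diagrams of varieties}

\begin{num}\label{num:R}
A \emph{diagram} is an ordered set $I$ with a functor $X:I\to\V$. A morphism
$(I,X)\to(I',X')$ is a monotone map $u$ with a natural transformation
$\theta:X\to X'u$. A \emph{chain} is a finite nonempty totally ordered subset.
For $i\le j$, we let $U_{ij}$ be the domain of $X_i\to X_j$. It is open in $X_i$
and closed in $X_j$.

Let $V$ be a finite set with a map to $I$, with fibres $V_i$. For a point $v$ of
$\A^V-0$, let $|v|$ be the set of those $i$ such that the component of $v$ in
$\A^{V_i}$ is nonzero. The points for which $|v|$ is a chain form a closed
subset $B$ of $\A^V-0$. We construct a reduced variety $R(I,V)$ whose points are
the pairs
$$(v,x)\quad\text{with } v\in B,\ x\in X_{\min|v|}.$$
For $j\in I$, let $B_j\subset B$ be the open subset where $j\in|v|$. Let $R_j$
be the set of pairs with $v\in B_j$ and $x\in U_{\min|v|,j}$. It is closed in
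$B_j\times X_j$, being the union of the sets
$\{|v|\subset\tau\}\times U_{\min\tau,j}$ over the chains $\tau\ni j$ in the
image of $V$. We give it the reduced structure. The $R_j$ cover $R(I,V)$.

If $j,k$ are not comparable, then $B_j\cap B_k=\emptyset$. If $j<k$, then
$R_j\cap R_k$ is the open subset $\{v\in B_j\}$ of $R_k$, and the open subset
$\{v\in B_k,\ x\in U_{jk}\}$ of $R_j$. The immersion $U_{jk}\to X_k$ identifies
these two reduced schemes. The cocycle condition holds because $X$ is a functor,
so the $R_j$ glue. The result is separated, since $R_j\cap R_k$ is the graph of
a morphism inside $R_j\times_BR_k$. Up to nilpotents, the locus where $|v|$ is a
given chain $\tau$ is
\begin{equation}\label{eq:stratum}
X_{\min\tau}\times\prod_{i\in\tau}(\A^{V_i}-0).
\end{equation}

Consider a morphism $(u,\theta)$ and an injection $V\to V'$ above $u$. Let $O_i$
be the domain of $\theta_i$. The rule $(v,x)\mapsto(v,\theta_{\min|v|}(x))$ is
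defined on the union of the open sets $R_j\cap\{x\in O_j\}$. The set $B$ is
closed in $B'$. Over $B_j$, the inverse image of $R'_{u(j)}$ is
$R_j\cap\{x\in O_j\}$, which is closed in $B_j\times X'_{u(j)}$. So this rule is
a morphism $R(I,V)\to R(I',V')$ of $\V$, and $R$ is a functor.
\end{num}

\begin{num}
Until Proposition \ref{prop:ext} included, $H$ is a homology theory such that
\begin{equation}\label{eq:conical}
\text{the zero section induces the zero map } H(Y)\to H(Y\times\A^2)
\text{ for all } Y.
\end{equation}
We extend $H$ to ind-varieties by filtered colimits, which are exact in $\cA$.
For an infinite set $\Lambda$, let $\A^\Lambda$ be the ind-variety of the $\A^V$
with $V\subset\Lambda$ finite. Then $H(Y\times\A^\Lambda)=0$, so the boundary is
an isomorphism
\begin{equation}\label{eq:susp}
H_{i+1}\big(Y\times(\A^\Lambda-0)\big)\simeq H_i(Y),
\end{equation}
compatible with injections of infinite sets.

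Given a diagram $(I,X)$, choose a set $\Lambda$ over $I$ with infinite fibres,
and let $R(I)$ be the ind-variety of the $R(I,V)$, $V\subset\Lambda$. For
$J\subset I$, it contains $R(J)$ as the closed part where $|v|\subset J$. We put
$$h_i(I,J)=H_{i+1}\big(R(I)-R(J)\big),\qquad h_i(I)=h_i(I,\emptyset).$$
These objects fit in long exact sequences and commute with filtered unions.
\end{num}

\begin{lm}\label{lm:h}
The object $h(I,J)$ is independent of $\Lambda$ and functorial for morphisms of
pairs of diagrams. Moreover:
\begin{enumerate}
\item Let $u:(I,J)\to(I',J')$ be a morphism with $X=X'u$. Assume that, for each
$k$, it induces a bijection between the chains with $k$ elements not contained
in $J$ and those not contained in $J'$. Then $h(u)$ is invertible.
\item If $I$ has a greatest element $m$, then $h(I,\{m\})=0$.
\item Let $I$ be finite and let $(u,\theta)$, $(u',\theta')$ be two morphisms
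from $(I,X)$ to $(I',X')$. Assume that $u\le u'$ and that $\theta'$ is the
composite of $\theta$ with $X'u\to X'u'$. Then they induce the same map on $h$.
\end{enumerate}
\end{lm}
\begin{proof}
We first prove (1) for any injection $\Lambda\to\Lambda'$ above $u$. Filter both
sides by the cardinality of $|v|$. The successive differences are disjoint
unions of strata \eqref{eq:stratum}. They correspond under $u$, and have the
same homology by \eqref{eq:susp}. The five lemma and a passage to the colimit
give (1).

For $u=\id$, this shows that enlarging $\Lambda$ does not change $h$. A
permutation of $\Lambda$ over $I$ with finite support acts trivially on $h$,
since $h$ can be computed with the complement of its support. On each finite
subset, two injections $\Lambda\to\Lambda'$ above the same map $u$ differ by
such a permutation of $\Lambda'$. So they induce the same map, which proves
independence and functoriality.

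For (2), filter by the cardinality of $|v|-\{m\}$. Each stratum has a factor
$\A^{\Lambda_m}$, so its homology vanishes.

By (1), a union of two downward closed subsets gives a Mayer--Vietoris sequence.
It follows by induction on the finite set $I$ that the projection
$I\times[1]\to I$ induces an isomorphism on $h$, for the diagram pulled back
from $I$. Indeed, if $I$ has a greatest element we use (2), and otherwise $I$ is
empty or is the union of two smaller downward closed subsets. So the two
inclusions $I\to I\times[1]$ induce the same map. This gives (3).
\end{proof}

\subsection{The extension theorem}

\begin{prop}\label{prop:ext}
There is a cohomological functor $\bar H$ on $(\Be)^c$, functorial in $H$, with
the following properties.
\begin{enumerate}
\item The homology theory $\bar H(M(-)[i])$ is naturally isomorphic to $H$.
\item If $H_i=\Phi(M(-)[i])$ for a cohomological functor $\Phi$ on $\SH(S)^c$,
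then $\bar H$ is naturally isomorphic to the restriction of $\Phi$.
\item The functor attached to $H(-\times\A^1)$ is $\bar H(-\otimes L)$,
compatibly with {\rm(1)} and {\rm(2)}.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} Let $K$ be a simplicial set over the nerve $N\V$. Let $P(K)$ be
the set of pairs $(\tau,x)$, with $\tau\subset\mathbb N$ finite and nonempty and
$x:\Delta^\tau\to K$ a simplex, ordered by restriction. Taking the last vertex
of $x$ defines a diagram $X:P(K)\to\V$. For $K'\subset K$ we put
$h(K,K')=h(P(K),P(K'))$. This is functorial, has long exact sequences and
commutes with filtered unions.

A chain of $P(K)$ not contained in $P(K')$ amounts to a chain of sets with
greatest element $\tau$ and a simplex $\Delta^\tau\to K$ not in $K'$. So by
Lemma \ref{lm:h}(1), $h(K,K')$ is invariant under pushout along any map
$K'\to K''$.

Consider a simplex $\Delta^n\to N\V$ with last vertex $Y$. We claim that the
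canonical morphism of diagrams $P(\Delta^n)\to(*,Y)$ is an isomorphism on $h$.
It has a section $(\{m\},n)$ for each $m$. On a finite subset of $P(\Delta^n)$,
and for $m$ large, we have
$$(\tau,x)\le(\tau\cup\{m\},x\cup n)\ge(\{m\},n).$$
By Lemma \ref{lm:h}(3), the map induced by the inclusion of this subset factors
through $h(*,Y)$. This proves the claim. Hence $h$ inverts
$\{n\}\subset\Delta^n$.

By Mayer--Vietoris, $h$ inverts the inclusion of $\{n\}$ in any nonempty union
of faces containing $n$, for example in the horn $\Lambda^n_n$. For $0<i<n$, the
horn $\Lambda^n_i$ is obtained from such a union by pushout along
$\Lambda^{n-1}_i\subset\Delta^{n-1}$. By induction $h$ inverts
$\Lambda^n_i\subset\Delta^n$ for $0<i\le n$, and so all right anodyne maps. In
particular it inverts the projections $K\times\Delta^1\to K$.

We now use the contravariant model structure on simplicial sets over $N\V$
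\cite[\S\S2.1.4, 2.2]{HTT}. It presents the presheaves of spaces on $\V$, the
object $K$ corresponding to the colimit over $K$ of representable presheaves.
Every object has a right anodyne map to a fibrant one, and weak equivalences
between fibrant objects are homotopy equivalences over $N\V$. So $h$ inverts all
weak equivalences. It is thus an excisive homology theory on pairs of
presheaves. As in topology, it extends to the Spanier--Whitehead category and to
its idempotent completion. The latter is the free idempotent complete stable
$\infty$-category $\mathscr F$ on $\V$. We write $[Y]$ for the image of $Y$.

\emph{Step 2.} Put $\Sigma=\A^\Lambda-0$. By Step 1, if $K$ is the nerve of an
ordered set whose greatest element is sent to $Y$, the morphism
$R(P(K))\to Y\times\Sigma$ is an isomorphism on $H$. This identifies $h_i([Y])$
with $H_{i+1}(Y\times\Sigma)$, naturally in $Y$.

Regard a square \eqref{eq:square} as a map $K=\Delta^1\times\Delta^1\to N\V$.
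Let $e$ be the edge $Z\to Y$, let $e'$ be the edge $Z\to\emptyset$, and let $z$
be their common vertex. The morphism of pairs $(e,z)\to(K,e')$ represents the
map $[Y]/[Z]\to[Y-Z]/[\emptyset]$. After applying $R\circ P$, it maps to the
morphism of closed pairs
$$(Y\times\Sigma,Z\times\Sigma)\to((Y-Z)\times\Sigma,\emptyset).$$
The comparison maps are isomorphisms on absolute homology, hence on relative
homology, and the displayed morphism is the identity on relative homology. So
$h$ kills $[\emptyset]$ and the total cofibres of the squares \eqref{eq:square}.
It therefore factors through the idempotent completion of the corresponding
Verdier quotient of $\mathscr F$. By the universal properties, this is the
opposite of $(\Be)^c$. This defines $\bar H$.

The same comparison shows that the homology theory attached to $\bar H$ is
$H_{i+1}(-\times\Sigma)$, with its boundary maps. The isomorphism
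\eqref{eq:susp} anticommutes with boundaries. Indeed, for closed subsets
$Z_1,Z_2$ of a variety $T$, the sum of the two iterated boundaries is the
composite
$$H_i(T-(Z_1\cup Z_2))\to H_{i-1}((Z_1\cup Z_2)-(Z_1\cap Z_2))
\to H_{i-2}(Z_1\cap Z_2),$$
which vanishes because the first map factors through $H_{i-1}(Z_1\cup Z_2)$.
Multiplying \eqref{eq:susp} by $(-1)^i$, we get (1).

\emph{Step 3.} For (2), we work in the ind-completion of $(\SH(S)^c)^{op}$, to
which $\Phi$ extends by filtered colimits. We still write $[Y]$ for the image of
an ind-variety. For $I=P(K)$ there are maps
$$
[R(I)]\leftarrow\colim_{i\in I}[R(I_{\le i})]\to
\colim_{i\in I}[X_i\times\Sigma]\xrightarrow{\partial}
\big(\colim_{i\in I}[X_i]\big)[1]\to\big(\colim_K[X]\big)[1],
$$
natural in $K$ and $\Lambda$. We claim that they are equivalences. Maps out of a
compact object define a homology theory satisfying \eqref{eq:conical}, by Lemma
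\ref{lm:null}. So we may use \eqref{eq:susp} and Lemma \ref{lm:h}, which settle
the second and third maps. Both sides of the first map, as functors of a
downward closed subset of $I$, satisfy Mayer--Vietoris and preserve filtered
unions. They agree on the finite sets $I_{\le i}$, hence on $I$.

The last map is induced by the last vertex map $NP(K)\to K$. As $NP$ preserves
colimits and monomorphisms, we may assume $K=\Delta^n$. The inequalities of Step
1 then show that the inverse image of each $\{j,\dots,n\}$ in $P(\Delta^n)$ is
contractible, so the map is cofinal.

Applying $\Phi$ gives an isomorphism of homology theories on pairs of simplicial
sets over $N\V$, which proves (2). Finally $R$ and all the maps above commute
with the product by $\A^1$, which proves (3).
\end{proof}

\begin{thm}\label{thm:main}
The functor sending $\Phi$ to the theory $H_i(X,n)=\Phi(M(X)(n)[2n+i])$ is an
equivalence from cohomological functors $(\SH(S)^c)^{op}\to\cA$ to stable
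homology theories with values in $\cA$.
\end{thm}
\begin{proof}
The category $\T^c$ is the colimit of $(\Be)^c$ along $-\otimes L$. So a
cohomological functor on $\T^c$ is a sequence of cohomological functors $\Phi_n$
on $(\Be)^c$ with isomorphisms $\Phi_n\simeq\Phi_{n+1}(-\otimes L)$. By Lemma
\ref{lm:null} and Proposition \ref{prop:ext}, a stable homology theory $H$ gives
such a functor $\bar H=(\bar H_n)$, from which $H$ is recovered. If $H$ comes
from $\Phi$, then $\bar H\simeq\Phi\pi$.

The functor $\pi:\T\to\SH(S)$ preserves compact objects and, by Lemma
\ref{lm:tel}, has a fully faithful right adjoint. It is thus a smashing
localization. By a theorem of Krause \cite[\S\S4, 11]{Kra}, composition with
$\pi$ identifies the category of cohomological functors on $\SH(S)^c$ with that
of the cohomological functors on $\T^c$ which kill every morphism killed by
$\pi$. It remains to show that $\bar H$ has this property.

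The alternating group $\mathfrak A_5$ acts on $\bar H_n(A\otimes L^5)$, and it
acts trivially when $A=M(Y)[i]$. A perfect group which acts trivially on the
outer terms of a three term exact sequence acts trivially on the middle term. So
the action is trivial for every compact $A$. By stability, $\sigma$ acts
trivially on $\bar H_n(A\otimes L^3)$.

The values of $\bar H$ lie in a small abelian subcategory of $\cA$. Composing
with an exact faithful functor, we may assume that they are abelian groups.
Write ${}^\vee$ for $\Hom(-,\mathbb Q/\ZZ)$. Extend the homological functor
$\bar H^\vee$ to $\T$ by filtered colimits and dualize again. By Brown
representability we get an object $E=(E_n)$ of $\T$ such that $\Hom(-,E)$ is
$\bar H^{\vee\vee}$ on $\T^c$ and turns filtered colimits into limits.

The functor $\Hom(-,\Omega^3E_n)$ on $\Be$ also turns filtered colimits into
limits. Since $\sigma$ acts trivially on its values on compact objects, it acts
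trivially on all its values. So $\sigma$ is the identity of $\Omega^3E_n$. By
Lemma \ref{lm:tel}, $\Hom(-,E)$ factors through $\pi$. Its subfunctor $\bar H$
therefore kills every morphism killed by $\pi$.
\end{proof}

\section{The niveau spectral sequence}

In this section $S$ is excellent and has a dimension function $\delta$, extended
to schemes as in \cite[\S1.1]{BD}. We write $\delta(X)$ for its maximum on $X$,
and $X_{(p)}$ for the set of points where $\delta=p$.

We fix a stable homology theory $H$. By Theorem \ref{thm:main} and the six
operations, $H$ is covariant for proper morphisms and contravariant for \'etale
morphisms. These maps extend the given ones, satisfy base change and are
compatible with localization sequences.

\subsection{The differentials}

\begin{num}
An \emph{$S$-field} is the function field $K$ of an integral variety, which is
then called a model of $K$. We put
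$$\hat H_{q,n}(K)=\colim_UH_{q+\delta(K)-n}(U,n),$$
the colimit being taken over the models $U$, with $\delta(K)=\delta(U)$. For a
variety $X$, let $D_p(X)$ be the colimit of the $H(Z,n)$ over the closed subsets
$Z\subset X$ with $\delta(Z)\le p$. As in \cite[\S3]{BO}, these objects belong
to an exact couple, which gives the convergent spectral sequence
\begin{equation}\label{eq:ss}
E^1_{p,q}(X,n)=\bigoplus_{x\in X_{(p)}}\hat H_{q,n}(\kappa(x))
\Rightarrow H_{p+q-n}(X,n).
\end{equation}
It is functorial on $\V$. So the component $d^x_y$ of $d^1$ vanishes unless $y$
is a specialization of $x$, and then it depends only on the one-dimensional
local domain $A=\mathcal O_{\overline{\{x\}},y}$. We denote it by $\partial_A$,
or by $\partial_v$ when $A$ is the ring of a discrete valuation $v$.
\end{num}

\begin{lm}\label{lm:milnor}
If $Z\subset\A^1_T$ is closed and finite over $T$, then $H(Z)\to H(\A^1_T)$ is
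zero. For any $S$-field $K$ there is an exact sequence
\begin{equation}\label{eq:milnor}
0\to\hat H_{q,n}(K)\xrightarrow{r}\hat H_{q,n+1}(K(t))\xrightarrow{d}
\bigoplus_x\hat H_{q,n+1}(\kappa(x))\to0,
\end{equation}
where $x$ runs over the closed points of $\A^1_K$ and $r$ is induced by the
suspension isomorphism.
\end{lm}
\begin{proof}
The hyperbola $xy=1$ defines a morphism $\A^1_Z\to\A^2_Z$ of $\V_{\A^1_Z}$. Its
fibre at $x=0$ is zero and its fibre at $x=1$ is the section $1$ of $\A^1_Z$.
Since $p^*$ is fully faithful, this section induces zero on $H$. By translation,
so does every section. The inclusion of $Z$ in $\A^1_T$ is such a section
followed by the finite morphism $\A^1_Z\to\A^1_T$, whence the first assertion.
The second follows by taking the colimit of the localization sequences of the
pairs $(\A^1_T,Z)$, for $T$ a model of $K$.
\end{proof}

\begin{thm}\label{thm:diff}
There is a unique family of maps $\Tr_{K'/K}:\hat H_{q,n}(K')\to\hat H_{q,n}(K)$,
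indexed by the finite extensions of $S$-fields, such that the differential $d^1$
of \eqref{eq:ss} is given by formula \eqref{eq:weil} for every variety $X$.
These maps are compatible with composition.
\end{thm}
\begin{proof}
Define $\Tr_{K'/K}$ as the colimit of the direct images along finite morphisms
of models. This is compatible with composition. To compute $d^x_y$, we may
assume that $X$ is integral with generic point $x$. Its normalization
$\nu:\tilde X\to X$ is finite. Shrinking $X$ around $y$, we may assume that
$\nu$ is an isomorphism outside $Y=\overline{\{y\}}$. Then the boundary of the
pair $(X,Y)$ is that of $(\tilde X,\nu^{-1}Y)$ followed by $\nu_*$. The colimit
over the neighbourhoods of $y$ gives \eqref{eq:weil}.

For uniqueness, consider $A=K+tK'[t]_{(t)}$. It is a one-dimensional local
domain, essentially of finite type over $S$, with residue field $K$ and
normalization $K'[t]_{(t)}$. Formula \eqref{eq:weil} reads
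$\partial_A=\Tr_{K'/K}\circ\,\partial_{v_t}$, and $\partial_{v_t}$ is an
epimorphism by \eqref{eq:milnor}.
\end{proof}

\subsection{The second page}

\begin{thm}\label{thm:BO}
Let $S$ be the spectrum of a field, with $\delta$ the dimension, and let $X$ be
a smooth variety of pure dimension $d$. Let $\mathcal H_{q,n}$ be the Zariski
sheaf on $X$ associated with $U\mapsto H_{d+q-n}(U,n)$. Then
$$0\to\mathcal H_{q,n}\to E^1_{d,q}(-,n)\to\cdots\to E^1_{0,q}(-,n)\to0$$
is a flasque resolution, and
$E^2_{d-p,q}(X,n)=H^p_{\mathrm{Zar}}(X,\mathcal H_{q,n})$.
\end{thm}
\begin{proof}
Let $Z\subset X$ be closed of dimension at most $p<d$, and let $x\in Z$ be a
closed point. Gabber's presentation lemma (\cite[3.1.1]{CTHK}, and \cite{HK} for
finite fields) provides a neighbourhood $U$ of $x$, an open subset
$T\subset\A^{d-1}$ and an \'etale morphism $\phi:U\to\A^1_T$ with the following
properties. The scheme $Z_U=Z\cap U$ is finite over $T$, the map $\phi$ embeds
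it as a closed subscheme, and $\phi^{-1}\phi(Z_U)=Z_U$.

Let $T_0$ be the image of $Z_U$ in $T$. The closed subset
$Z'=\phi^{-1}(\A^1_{T_0})$ of $U$ has dimension at most $p+1$. By base change,
$H(Z_U)\to H(Z')$ factors as
$H(Z_U)\to H(\A^1_{T_0})\xrightarrow{\phi^*}H(Z')$. It is zero by Lemma
\ref{lm:milnor}.

The same holds on every open subset of $X$. So $D_p\to D_{p+1}$ vanishes after
sheafification for $p<d$. The sheafified exact couple thus breaks into short
exact sequences, which splice to the stated resolution. Its terms are direct
sums of skyscraper sheaves, hence flasque.
\end{proof}

\begin{rem}\label{rem:sharp}
Over a field $k$, choose a nonzero abelian group $G$ with an isomorphism
$G\simeq G\otimes\ZZ[k]$. Put $H_0(X,n)=G\otimes\ZZ[X(k)]$, and $H_i=0$ for
$i\neq0$. All the axioms hold except the one on $\sigma$. On $\A^1$, the sheaf
$H_0$ is nonzero and vanishes at the generic point. So Theorems \ref{thm:main}
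and \ref{thm:BO} fail without that axiom.

Theorem \ref{thm:BO} does not extend to the spectrum $S$ of a discrete valuation
ring. Evaluating a theory over the residue field on special fibres gives a
theory which vanishes at the generic point of $S$, but in general not on $S$.
\end{rem}

\subsection{Residue systems}

We now take for $\cA$ the category of abelian groups.

\begin{df}\label{df:res}
A \emph{residue system} $N$ consists of a group $N(K)$ for each $S$-field $K$
and a map $\partial_A:N(\operatorname{Frac}A)\to N(\kappa(A))$ for each
one-dimensional local domain $A$ essentially of finite type over $S$. Both are
functorial for isomorphisms. We require that, for each variety $X$, the
$\partial_A$ are the components of a differential of square zero on
$C_p(X,N)=\bigoplus_{x\in X_{(p)}}N(\kappa(x))$.

A \emph{stable residue system} is a family of residue systems $N_n$, $n\in\ZZ$,
with natural maps $r:N_n(K)\to N_{n+1}(K(t))$ such that:
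\begin{enumerate}
\item the induced maps $C_p(X,N_n)\to C_{p+1}(X\times\A^1,N_{n+1})$ commute with
the differentials;
\item the analogue of \eqref{eq:milnor} is exact;
\item the image of $r^3:N_n(K)\to N_{n+3}(K(t_1,t_2,t_3))$ is fixed pointwise by
$\sigma$.
\end{enumerate}
\end{df}

For each $q$, the family $\hat H_q=(\hat H_{q,n})_n$ is a stable residue system.
Condition (1) holds because the suspension isomorphism induces a morphism of
exact couples. We write $\hat E_q$ when $H$ is represented by $E\in\SH(S)$.
Recall from \cite{BD} that the $\delta$-homotopy t-structure is the one whose
non-negative part is generated by the objects $M(X)(n)[\delta(X)+n]$.

\begin{thm}\label{thm:heart}
An object $E$ of $\SH(S)$ is $\ge0$ (resp. $\le0$) for the $\delta$-homotopy
t-structure if and only if $\hat E_q=0$ for $q<0$ (resp. $q>0$). The functor
$E\mapsto\hat E_0$ is an equivalence from the heart to the category of stable
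residue systems.
\end{thm}
\begin{proof}
We use Beilinson's t-structure on spectra with a finite increasing filtration
(\cite[Appendix]{Bei}, \cite{Ari}). An object is $\ge0$ (resp. $\le0$) when each
$\mathrm{gr}_p$ is $\ge p$ (resp. $\le p$). Taking the $E^1$-term identifies the
heart with the bounded complexes of abelian groups.

\emph{Step 1.} For $F\in\Be$, let $F(K)$ be the colimit of $F$ over the models
of $K$. The groups $N_q(F)(K)=\pi_{q+\delta(K)}F(K)$ form a residue system. Let
$\phi_pF$ be the left Kan extension of $F$ from the varieties with
$\delta\le p$. Its value on $X$ is the colimit of the $F(Z)$, for $Z\subset X$
closed with $\delta(Z)\le p$. This is a finite filtration of $F(X)$, natural in
$F$ and $X$, with $\mathrm{gr}_p=\bigoplus_{x\in X_{(p)}}F(\kappa(x))$.

Truncating it in Beilinson's sense and forgetting the filtration, we get a
cofibre sequence $F'\to F\to F''$. The localization sequences of $\mathrm{gr}_p$
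are split, so $F'$ and $F''$ lie in $\Be$. Moreover
$F'(K)=\tau_{\ge\delta(K)}F(K)$. If $N_q(F)=0$ for $q<0$ and $N_q(G)=0$ for
$q\ge0$, then any map $F\to G$ lifts to a filtered map $\phi F\to\phi G$, and so
is zero. Hence the vanishing of the $N_q$ defines a t-structure on $\Be$.

An object $F$ of its heart is, naturally in $F$ and $X$, the spectrum attached
to the complex $C(X,N_0(F))$. Conversely, for a residue system $N$, the
complexes $C(X,N)$ are functorial on $\V$ and have short exact localization
sequences. They define an object of the heart with $N_0=N$. So $N_0$ is an
equivalence from this heart to residue systems.

\emph{Step 2.} Write $E\in\SH(S)$ as a sequence $(F_n)$, by Lemma \ref{lm:tel}.
Then $\hat E_{q,n}=N_{q-n}(F_n)$. Let $G$ be a truncation of some $F_n$. By
Lemma \ref{lm:milnor}, the differential of each $N_q(G)$ on $\A^1_K$ is
surjective. Therefore
\begin{equation}\label{eq:loop}
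N_q(\Omega G)(K)=\ker\Big(N_{q-1}(G)(K(t))\to
\bigoplus_xN_{q-1}(G)(\kappa(x))\Big).
\end{equation}
It follows that $\Omega\tau_{\ge-n-1}F_{n+1}\simeq\tau_{\ge-n}F_n$, and likewise
for the complementary truncations. So $E'=(\tau_{\ge-n}F_n)$ and
$E''=(\tau_{<-n}F_n)$ are objects of $\T$. The action of $\sigma$ on their terms
is a truncation of its action on those of $E$. Hence they lie in $\SH(S)$.

Orthogonality holds termwise, so the conditions of the statement define a
t-structure on $\SH(S)$. By \eqref{eq:ss} and the definition of $\hat E_q$, we
have $\hat E_q=0$ for all $q\ge0$ if and only if $\pi_iF_n(X)=0$ whenever
$i\ge\delta(X)-n$. This says that $E$ is negative for the $\delta$-homotopy
t-structure. So the two t-structures agree.

\emph{Step 3.} Let $(F_n)$ and $(G_n)$ be in the heart. The spaces of maps
$F_n\to G_n$ are discrete. So a morphism is a sequence of such maps compatible
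with the structural equivalences. By Step 1 and \eqref{eq:loop}, it is a
sequence of morphisms of residue systems commuting with $r$. Thus
$E\mapsto\hat E_0$ is fully faithful.

Given a stable residue system $(N_n)$, let $F_n(X)$ be the spectrum attached to
the complex with $C_p(X,N_n)$ in degree $p-n$. By condition (1), $r$ induces
maps $F_n\to\Omega F_{n+1}$. Filter by the value of $\delta$ at the image of a
point in $X$. Condition (2) then shows that these maps are equivalences. By
condition (3), the equivalence $F_n\to\Omega^3F_{n+3}$ is invariant under
$\sigma$, so $\sigma$ is homotopic to the identity. By Lemma \ref{lm:tel},
$(F_n)$ is an object of $\SH(S)$. It lies in the heart and is sent to $(N_n)$.
\end{proof}

\begin{rem}
In particular, every line of the first page of a stable homology theory with
values in abelian groups is the first page of a motivic spectrum in the heart.
By \cite[\S3]{DFJ}, its coefficients then form a Milnor--Witt cycle module. They
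need not form a cycle module in the sense of Rost, as Milnor--Witt K-theory
shows.
\end{rem}

\end{document}
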